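\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Ann}{\operatorname{Ann}}

\begin{document}

\title{Ideals in enveloping algebras of indefinite Kac-Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\g$ be a complex Kac-Moody algebra whose generalized Cartan matrix is
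indecomposable and of indefinite type, but not necessarily symmetrizable.
Using the contraction subalgebra of a Coxeter element, we determine all
prime and all primitive ideals of the enveloping algebra $U(\g)$. It follows
that Duflo's theorem holds for $\g$. We also prove the ascending chain
condition for two-sided ideals of $U(\g)$. (When the matrix is invertible,
the augmentation ideal is the only non-zero proper two-sided ideal.)

\medskip\noindent
\textbf{Keywords:} Kac-Moody algebra, primitive ideal, contraction
subalgebra, Coxeter element
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M$ be a module over a complex Lie algebra $\g$. Its
\textbf{annihilator} is the two-sided ideal
\[
\Ann(M):=\{u\in U(\g)\colon u.M=0\}
\]
of the enveloping algebra, and annihilators of simple modules are called
\textbf{primitive ideals}. Simple modules can seldom be classified, and a
basic problem of representation theory is to classify their annihilators
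instead; see \cite{Dixmier}. For finite-dimensional semisimple $\g$ the
central result is Duflo's theorem \cite{Duflo}: every primitive ideal is the
annihilator of a simple highest weight module. From now on, ideals of
associative algebras are two-sided.

Much less is known for infinite-dimensional Kac-Moody algebras. In the
symmetrizable case, Chari \cite{Chari} proved that the annihilator of a
Verma module is generated by central elements. Biswal and Sierra
\cite{BiswalSierra} treated arbitrary ideals in affine type. They showed
that the central quotients of $U(\g)$ at non-zero level are simple rings,
that all proper quotients of the one at level zero have polynomial growth,
and that similar statements hold for Poisson ideals. Their work rests on the
realization of affine algebras by loops, which is not available in
indefinite type. As far as we know, the primitive ideals have not been
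determined for any Kac-Moody algebra of indefinite type.

In this article we determine them for all such algebras. Write $\g'$ for the
derived algebra of $\g$ and $\cc$ for its center. For a linear form $\chi$
on $\cc$, let $U_\chi$ be the quotient of $U(\g)$ by the ideal generated by
the elements $c-\chi(c)$ with $c\in\cc$.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $A$ be an indecomposable generalized Cartan matrix of indefinite type,
and let $\g$ be the complex Kac-Moody algebra $\g(A)$ or its derived algebra.
\begin{enumerate}
\item If $\chi\neq0$, then $U_\chi$ is a simple ring.
\item Every non-zero ideal of $U_0=U(\g/\cc)$ contains $\g'/\cc$. In
particular, the augmentation ideal is the only non-zero proper ideal of
$U(\g'/\cc)$.
\item The primitive ideals of $U(\g)$ are the kernels of the maps
$U(\g)\to U_\chi$ and the annihilators of the one-dimensional modules. Each
of them is the annihilator of a simple highest weight module.
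\end{enumerate}
Moreover, $U(\g)$ satisfies the ascending chain condition on ideals.
\end{theorem}

When $A$ is invertible, as it is for $E_{10}$ and $E_{11}$, we have
$\g=\g'$ and $\cc=0$. The theorem then says that $U(\g)$ acts faithfully on
every module on which $\g$ does not act by zero. For instance, $U(\g)$ has
no analogue of the Joseph ideal \cite{Joseph}, the annihilator of a minimal
representation. We shall also see that every non-zero coadjoint orbit is
then Zariski dense in the full dual of $\g$.

Assertion~2 separates indefinite type from the other two types. In finite
and in affine type, $U(\g'/\cc)$ has infinitely many primitive ideals, since
it has infinitely many finite-dimensional simple modules. Enveloping
algebras with a single non-zero proper ideal were found earlier by Penkov
and Petukhov \cite{PenkovPetukhov}, who confirmed a conjecture of Baranov on
non-diagonal direct limits of finite-dimensional simple Lie algebras. Those
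Lie algebras are locally finite, whereas ours are finitely generated. The
chain condition should be compared with the conjecture of Petukhov and
Sierra \cite{PetukhovSierra} that it holds for the positive Witt algebra.

Our method comes from the study of contraction groups by Baumgartner,
Ramagge and R\'emy \cite{BRR}. They decide whether a hyperbolic element $h$
of a complete Kac-Moody group contracts a root group by locating the root
relative to an axis of $h$. For irreducible Weyl groups that are neither
spherical nor affine they find a root which contains both ends of the axis,
so that its root group is contracted by $h$ and by $h^{-1}$. We prove a
sharp form of this phenomenon in the Lie algebra: for a Coxeter element,
\textit{every} root, real or imaginary, that stays positive along the axis
is contracted in both directions (Corollary~\ref{cor:contraction}). The
contraction subalgebra is therefore one half of a triangular decomposition
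of $\g$. Unlike the standard half, it has the property that any finitely
many of its elements commute with all root vectors belonging to walls
sufficiently far out on the axis. Commutation of distant root groups was
used before by Caprace and R\'emy \cite{CapraceRemy}, to restrict the finite
quotients of Kac-Moody groups.

Two further tools are borrowed. The use of a Perron-Frobenius eigenvector of
a Coxeter transformation to sort roots is familiar from the theory of wild
quivers, and Lemma~\ref{lem:eigenform} and Proposition~\ref{prop:neutral}
are close to results of de la Pe\~na and Takane \cite{PenaTakane} and Ringel
\cite{Ringel}. We include proofs that need no invariant form. The way we
shorten elements of an ideal in Proposition~\ref{prop:intersection} is a
standard device of ring theory; compare \cite{Martindale,Passman}.

\section{Framework}\label{sec:frame}

We work over an arbitrary field $K$ of characteristic zero, because we will
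have to extend scalars. Until the end of Section~\ref{sec:proof}, $A$ is an
indecomposable $n\times n$ generalized Cartan matrix of indefinite type, and
$\g$ is either the algebra $\g(A)$ of \cite[Chapter~1]{Kac} over $K$ or its
derived algebra. It is graded by the root lattice
$Q=\bigoplus_i\mathbb{Z}\alpha_i$:
\[
\g=\h\oplus\bigoplus_{\alpha\in\Delta}\g_\alpha,\qquad
\Delta=\Delta_+\sqcup\Delta_-\,.
\]
The derived algebra $\g'$ is generated by the Chevalley generators
$e_i,f_i$. The center $\cc$ is the common kernel of the $\alpha_i$ in $\h$,
and it lies in $\g'$. We write $\gamma^\vee$ for the coroot of a real root
$\gamma$, $\hgt$ for the height, and $W=\langle s_1,\dots,s_n\rangle$ for the
Weyl group. A \textbf{root vector} is a non-zero element of some
$\g_\alpha$ with $\alpha\in\Delta$.

We use the following facts. They are stated in \cite{Kac} over $\C$, and
they hold over $K$ with the same proofs.
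\begin{itemize}
\item[(K1)] A root vector belonging to a positive root does not commute with
all the $f_i$ \cite[Lemma~1.5]{Kac}.
\item[(K2)] A $Q$-graded ideal of $\g$ lies in $\cc$ or contains $\g'$
\cite[Proposition~1.7]{Kac}. In particular, every root vector generates the
ideal $\g'$.
\item[(K3)] Root vectors belonging to real roots are locally $\ad$-nilpotent.
Every $w\in W$ lifts to an automorphism $\widetilde w$ of $\g$ that preserves
$\h$ and maps $\g_\alpha$ onto $\g_{w\alpha}$ \cite[Lemmas~3.5 and~3.8]{Kac}.
\item[(K4)] No non-empty sum of positive roots vanishes on all the
$\alpha_i^\vee$ \cite[Theorem~4.3]{Kac}.
\item[(K5)] There is a positive imaginary root $\delta$ with
$\delta(\alpha_i^\vee)<0$ for all $i$, and $m\delta$ is a root for all
$m\geq1$ \cite[Theorem~5.6 and Proposition~5.5]{Kac}.
\end{itemize}
The last two facts express that $A$ is of indefinite type. We fix a root
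$\delta$ as in (K5).

Fix also $\chi\in\cc^*$, and a basis $\mathcal{B}$ of a complement of $\cc$
in $\g$ that consists of root vectors and elements of $\h$. For any total
order on $\mathcal{B}$, the ordered monomials in $\mathcal{B}$ form a basis
of $U_\chi$. The \textbf{degree} of an element of $U_\chi$ refers to the
usual filtration, whose associated graded algebra is $S(\g/\cc)$. The
leading term of $u\neq0$ in $S(\g/\cc)$ is denoted by $\overline{u}$. We say
that an ideal of $U_\chi$ contains $\g'$ if it contains the image of $\g'$.

The commutative counterpart of $U_\chi$ is the quotient $S_\chi$ of $S(\g)$
by the elements $c-\chi(c)$. It is the polynomial ring on $\mathcal{B}$, and
$x\in\g$ acts on it by the derivation $\{x,\cdot\}$ extending $\ad x$. For a
Lie subalgebra $\mathfrak{s}$ of $\g$, let $U_\chi(\mathfrak{s})$ and
$S_\chi(\mathfrak{s})$ be the unital subalgebras generated by
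$\mathfrak{s}$. Symmetrization \cite[Section~2.4]{Dixmier} commutes with
multiplication by elements of $\cc$. Hence it induces an isomorphism of
$\g$-modules $S_\chi\to U_\chi$, which preserves degrees and maps each
$S_\chi(\mathfrak{s})$ onto $U_\chi(\mathfrak{s})$.

\section{Linear description of a contraction subalgebra}\label{sec:contraction}

Give $\g$ the topology in which the subspaces
$\bigoplus_{\hgt\alpha\geq N}\g_\alpha$, for $N\geq1$, form a basis of
neighborhoods of $0$. The \textbf{contraction subalgebra} of an automorphism
$\phi$ is the set of all $x\in\g$ with $\phi^m(x)\to0$ as $m\to\infty$. In
this section we compute it for a lift of a Coxeter element and derive the
three properties of it that we need.

\subsection{The roots along the axis of a Coxeter element}

Extend the numbering of the simple roots and reflections periodically, so
that $\alpha_{k+n}=\alpha_k$ and $s_{k+n}=s_k$. Put $w_0:=1$ and, for
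$k\geq1$,
\[
w_k:=s_1s_2\cdots s_k,\qquad \beta_k:=w_{k-1}\alpha_k,\qquad \tau:=w_n\,.
\]
Then $\tau w_k=w_{k+n}$ and $\tau\beta_k=\beta_{k+n}$. Speyer \cite{Speyer}
proved that in an infinite irreducible Coxeter group all the words
$(s_1\cdots s_n)^m$ are reduced. Thus $(w_k)$ is a minimal gallery along
which $\tau$ translates. The walls it crosses belong to the $\beta_k$, which
are pairwise distinct positive real roots, and
\begin{equation}\label{eq:inversions}
w_k\Delta_+=\bigl(\Delta_+\setminus\{\beta_1,\dots,\beta_k\}\bigr)
\cup\{-\beta_1,\dots,-\beta_k\}\,.
\end{equation}
The roots that lie in $w_k\Delta_+$ for all large $k$ therefore form the set
\[
\Psi:=\bigl(\Delta_+\setminus\{\beta_k\colon k\geq1\}\bigr)
\cup\{-\beta_k\colon k\geq1\}\,.
\]
We have $\Delta=\Psi\sqcup-\Psi$ and $\tau\Psi=\Psi$. For $k\leq n$ the root
$\beta_k$ lies in $\alpha_k+\sum_{j<k}\mathbb{Z}\alpha_j$. Hence
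$\beta_1,\dots,\beta_n$ is a basis of $Q$, and so is
$\beta_{mn+1},\dots,\beta_{mn+n}$ for each $m\geq0$.

For $\mu\in Q$ we have
\[
w_k\mu=w_{k-1}\mu-\mu(\alpha_k^\vee)\beta_k,\qquad
\hgt(w_k^{-1}\mu)=\hgt(w_{k-1}^{-1}\mu)-\mu(\beta_k^\vee)\,.
\]
Summing these relations over one period gives
\begin{align}
\tau\mu&=\mu-\sum_{k=1}^n\mu(\alpha_k^\vee)\beta_k\,,\label{eq:tau}\\
\hgt(\tau^{-1}\mu)&=\hgt\mu-\sum_{k=1}^n\mu(\beta_k^\vee)\,.\label{eq:height}
\end{align}
Since $w_k\alpha_k=-\beta_k$ and $w_{k+n-1}\alpha_k=\beta_{k+n}$, the first
relation also gives
\begin{equation}\label{eq:mesh}
\beta_k+\beta_{k+n}=\sum_{l=k+1}^{k+n-1}|\alpha_k(\alpha_l^\vee)|\,\beta_l\,.
\end{equation}

\subsection{A linear form that detects contraction}

\begin{lemma}[the end of the axis as a linear form]\label{lem:eigenform}
There are a homomorphism $\eta\colon Q\to\mathbb{R}$ and a number
$0<\theta<1$ such that $\eta\circ\tau=\theta\eta$, $\eta\geq0$ on $\Psi$, and
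$\eta(\delta)>0$. The numbers $b_k:=-\eta(\beta_k)$ are positive and tend to
zero.
\end{lemma}
\begin{proof}
Let $\mathcal{C}$ be the closed convex cone of homomorphisms
$Q\to\mathbb{R}$ that are non-negative on $\Psi$. It is not zero, because it
contains the accumulation points of the forms $\hgt\circ w_k^{-1}$ after
these have been scaled to norm one. Its elements are non-positive on the
basis $\beta_1,\dots,\beta_n$. So those that take the value $-1$ on
$\beta_1+\d\cdots+\beta_n$ form a compact convex base of $\mathcal{C}$. The
cone is stable under composition with $\tau$. By Brouwer's fixed point
theorem it contains some $\eta\neq0$ with $\eta\circ\tau=\theta\eta$ and
$\theta>0$.

We have $b_k\geq0$ and $b_{k+n}=\theta b_k$. If $b_k=0$, then
\eqref{eq:mesh} shows that $b_l=0$ whenever $\alpha_l$ is joined to
$\alpha_k$ in the Dynkin diagram. The diagram is connected, so all $b_l$
would vanish, and $\eta$ would be zero. Thus all $b_k$ are positive. By
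\eqref{eq:tau} and (K5),
\[
(\theta-1)\,\eta(\delta)=\sum_{k=1}^n\delta(\alpha_k^\vee)\,b_k<0\,.
\]
The root $\delta$ is positive and imaginary, so it lies in $\Psi$. It follows
that $\eta(\delta)>0$ and $\theta<1$, and hence that $b_k\to0$.
\end{proof}

The next result has no analogue in affine type, where $\tau$ fixes the
imaginary roots.

\begin{proposition}[no root is neutral]\label{prop:neutral}
The form $\eta$ vanishes on no root. Hence
$\Psi=\{\mu\in\Delta\colon\eta(\mu)>0\}$.
\end{proposition}
\begin{proof}
We must show that $N:=\Psi\cap\ker\eta$ is empty. This set is invariant under
$\tau^{\pm1}$. It consists of positive roots, because $\eta(-\beta_k)>0$.

Let $F$ be the set of those $\mu\in N$ for which $\mu(\beta_k^\vee)<0$ for
some $k\leq n$. We claim that $F$ is finite. Indeed, if
$\mu(\beta_k^\vee)=-m<0$, then reflecting $\mu$ in $\beta_k$ gives the
positive root $\mu+m\beta_k$, on which $\eta$ takes the value $-mb_k<0$. This
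root is not in $\Psi$, so it equals some $\beta_l$, and
$b_l=mb_k\geq\min\{b_1,\dots,b_n\}$. Only finitely many $l$ satisfy this
inequality, and $\mu=\beta_l-(b_l/b_k)\beta_k$ is determined by $k$ and $l$.
This proves the claim.

By \eqref{eq:height} we have $\hgt(\tau^{-1}\mu)\leq\hgt\mu$ for all
$\mu\in N\setminus F$. So for any $\mu\in N$ the positive roots
$\tau^{-m}\mu$, $m\geq0$, have bounded height, and the $\tau$-orbit of $\mu$
is finite. The sum $\nu$ of this orbit is fixed by $\tau$. By \eqref{eq:tau}
and the linear independence of $\beta_1,\dots,\beta_n$, it vanishes on all
the $\alpha_k^\vee$. This contradicts (K4).
\end{proof}

For $t\in\mathbb{R}$ let $\g^t$ be the sum of the homogeneous components of
$\g$ indexed by those $\mu\in Q$ with $\eta(\mu)=t$. We say that its elements
have \textbf{$\eta$-value} $t$. This defines a grading of $\g$, and
$\g^0=\h$ by Proposition~\ref{prop:neutral}. For $t\geq0$ we obtain
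subalgebras
\[
\uu_t:=\bigoplus_{s>t}\g^s,\qquad \uu:=\uu_0,\qquad
\pp:=\h\oplus\uu,\qquad \uu^-:=\bigoplus_{s<0}\g^s\,,
\]
and $\g=\uu^-\oplus\h\oplus\uu$.

\begin{corollary}[linear description of the contraction subalgebra]
\label{cor:contraction}
The contraction subalgebra of $\widetilde\tau^{-1}$ is $\uu$. If $\mu$ is a
root with $\tau^m\mu\in\Delta_+$ for all $m\in\mathbb{Z}$, then $\g_\mu$ is
contracted by both $\widetilde\tau$ and $\widetilde\tau^{-1}$.
\end{corollary}
\begin{proof}
If $\mu\in\Psi$, then $\tau^{-m}\mu$ is positive for large $m$, and
$\eta(\tau^{-m}\mu)=\theta^{-m}\eta(\mu)$ tends to infinity. So its height
tends to $+\infty$. For $\mu\in-\Psi$ it tends to $-\infty$, and $\h$ is
invariant. This proves the first claim. A root as in the second claim lies in
$\Psi$, and the same reasoning applies to the Coxeter element $\tau^{-1}$.
\end{proof}

\subsection{Three properties of the contraction subalgebra}

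For each $k\geq1$ choose a root vector $z_k\in\g_{-\beta_k}$. These vectors
belong to real roots and lie in $\uu$.

\begin{lemma}[contracted elements commute with distant root vectors]
\label{lem:commute}
Each element of $\uu$ commutes with $z_k$ for all but finitely many $k$.
\end{lemma}
\begin{proof}
Let $\mu\in\Psi$. For large $k$ the element $\mu-\beta_k$ has negative
height, and $\eta(\mu-\beta_k)>\eta(\mu)>0$. If it is a root, then it is a
negative root in $\Psi$, so it equals $-\beta_l$ for some $l$ with
$b_l>\eta(\mu)$. There are finitely many such $l$, and each determines $k$.
Hence $[\g_\mu,z_k]=0$ for all large $k$.
\end{proof}

\begin{lemma}[descent to the Cartan subalgebra]\label{lem:descent}
Let $t>0$ and $0\neq x\in\g^t$. There are root vectors $y_1,\dots,y_m$ in
$\uu^-$, whose $\eta$-values add up to $-t$, such that
$(\ad y_m)\cdots(\ad y_1)x\in\h\setminus\cc$.
\end{lemma}
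\begin{proof}
Suppose first that $x\in\g_\mu$. By Lemma~\ref{lem:commute} we can choose $k$
such that $\mu\in w_k\Delta_+$ and $[z_l,x]=0$ for all $l>k$. Put
$\mm:=\bigoplus_{\alpha\in w_k\Delta_-}\g_\alpha$. By (K1), a suitable product
of operators $\ad f_i$ maps $\widetilde w_k^{-1}x$ to a non-zero multiple of
a simple coroot. Therefore the $\mm$-submodule $U(\mm).x$ of $\g$ contains an
element of $\h\setminus\cc$.

The algebra $\mm$ is the direct sum of its subalgebras $\mm\cap\uu^-$ and
$\mm\cap\uu$. By \eqref{eq:inversions} the second one is spanned by the $z_l$
with $l>k$, so it annihilates $x$. The Poincar\'e-Birkhoff-Witt theorem now
gives $U(\mm).x=U(\mm\cap\uu^-).x$. Hence some product of root vectors of
$\uu^-$, whose roots add up to $-\mu$, maps $x$ into $\h\setminus\cc$.

In general, apply this to a non-zero component of $x$, lying in $\g_\mu$ say.
If $\mu'\neq\mu$ and $\eta(\mu')=t$, then $\mu'-\mu$ is not a root by
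Proposition~\ref{prop:neutral}. So the product we found annihilates the other
components of $x$.
\end{proof}

\begin{lemma}[the centralizer of $\uu_t$]\label{lem:centralizer}
An element of $\g$ that commutes with $\uu_t$ for some $t\geq0$ lies
in~$\cc$.
\end{lemma}
\begin{proof}
If $x$ commutes with $\uu_t$, then so do its $Q$-homogeneous components, and
$[y,x]$ commutes with $\uu_{t+|s|}$ for every $y\in\g^s$. The elements in
question therefore form a $Q$-graded ideal. If this ideal were not central,
it would contain $f_1,\dots,f_n$ by (K2). Since $\eta(\delta)>0$, all the
$f_i$ would then commute with $\g_{m\delta}$ for large $m$, contrary to (K1)
and (K5).
\end{proof}

\section{Outline of the proof}\label{sec:outline}

The first two assertions of the Main Theorem both say that a non-zero ideal
of $U_\chi$ contains $\g'$, and the remaining ones will follow from this
statement. By (K2), an ideal contains $\g'$ if and only if it contains
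$e_1$. So by Zorn's lemma it suffices to consider an ideal $I$ that is
maximal among the ideals not containing $\g'$, and to show that $I=0$.

\subsection{The criterion that allows cancellation}

\begin{lemma}[real root vectors can be cancelled]\label{lem:cancel}
Let $I$ be maximal among the ideals of $U_\chi$ not containing $\g'$. Let $z$
be a root vector belonging to a real root $\gamma$. If $v\in U_\chi$ and
$zv\in I$, then $v\in I$.
\end{lemma}
\begin{proof}
In $R:=U_\chi/I$ consider the right ideal
$T:=\{v\in R\colon z^Nv=0\text{ for some }N\}$. It is also a left ideal,
because $\ad z$ is locally nilpotent on $R$ and
\[
z^Nr=\sum_j\binom{N}{j}(\ad z)^j(r)\,z^{N-j}\qquad(r\in R)\,.
\]
Suppose that $T\neq0$. By maximality of $I$, the ideal $T$ contains the image
of $\g'$, and in particular that of $z$. Thus $z^N=0$ in $R$ for some $N$.

Complete $z$ to an $\mathfrak{sl}_2$-triple $(z,\gamma^\vee,z')$. The elements
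$\exp(j\ad z')z$ for $j=0,1,2$ form a basis of this copy of
$\mathfrak{sl}_2$. Their $N$-th powers vanish in $R$, since $\exp(j\ad z')$
is an automorphism of $R$. So the image of $U(\mathfrak{sl}_2)$ in $R$ is
finite-dimensional. Consequently $\gamma^\vee$ is algebraic in $R$, and
$\ad\gamma^\vee$ has only finitely many eigenvalues on $R$.

On the other hand, $\ad\gamma^\vee$ acts on $\g_{m\delta}$ by the scalar
$m\delta(\gamma^\vee)$. We have $\delta(\gamma^\vee)\neq0$, because one of
$\pm\gamma^\vee$ is a sum of simple coroots. Hence $\g_{m\delta}\subseteq I$
for large $m$. By (K2) the ideal $I$ contains $\g'$, a contradiction.
\end{proof}

\subsection{The three steps}

Suppose that $I\neq0$. We reach a contradiction as follows.
\begin{enumerate}
\item We show that $I$ contains a non-zero element of $U_\chi(\uu)$. We can
therefore choose a non-zero $u\in I\cap U_\chi(\pp)$ of least degree.
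\item By applying root vectors of $\uu^-$ to $u$, which does not raise the
degree, we arrange that $u$ lies in $U_\chi(\pp)$ but not in $U_\chi(\uu)$.
\item For large $k$, the vector $z_k$ commutes with every factor of $u$ that
does not come from $\h$. For a suitable such $k$ this gives $[u,z_k]=z_kv$,
where $v$ is a non-zero element of $U_\chi(\pp)$ of smaller degree. By
Lemma~\ref{lem:cancel}, $v$ lies in $I$.
\end{enumerate}
The same steps work for a prime ideal of $S_\chi$ that is stable under $\g'$.
In that setting primeness takes the place of Lemma~\ref{lem:cancel}.

\section{Proof of the Main Theorem}\label{sec:proof}

We establish a more general statement. In it, $Z$ denotes the central
subalgebra $U(\cc)$ of $U(\g)$.

\begin{theorem}[strong version of the Main Theorem]\label{thm:strong}
Let $K$ be a field of characteristic zero and $A$ an indecomposable
generalized Cartan matrix of indefinite type. Let $\g$ be the Kac-Moody
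algebra $\g(A)$ over $K$ or its derived algebra, and let $\chi\in\cc^*$.
\begin{enumerate}
\item Every non-zero ideal of $U_\chi$ contains $\g'$.
\item Every non-zero $\g'$-stable prime ideal of $S_\chi$ contains $\g'$. In
particular, this holds for non-zero prime Poisson ideals.
\item The prime ideals of $U(\g)$ are the ideals $\qq U(\g)$, where $\qq$ is a
prime ideal of $Z$, and the inverse images of the prime ideals of the
polynomial ring $U(\g/\g')$.
\end{enumerate}
Moreover, $U(\g)$ satisfies the ascending chain condition on ideals.
\end{theorem}

The first step of the outline needs a preparatory lemma.

\begin{lemma}[a test for proportionality]\label{lem:proportional}
Let $a,u\in U_\chi$ with $a\neq0$, and let $t\geq0$. If $aru=ura$ for $r=1$
and for all $r\in\uu_t$, then $u\in Ka$.
\end{lemma}
\begin{proof}
We may assume that $u\neq0$. The hypotheses give $[r,a]u=[r,u]a$ for
$r\in\uu_t$. Comparing the terms of degree $\deg a+\deg u$, we obtain
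$\{r,\overline a\}\,\overline u=\{r,\overline u\}\,\overline a$ in
$S(\g/\cc)$. Write $\overline a$ and $\overline u$ as polynomials in distinct
elements $x_1,\dots,x_m$ of $\mathcal{B}$, and let $D$ bound the absolute
values of their $\eta$-values. With $\partial_j:=\partial/\partial x_j$, the
identity reads
\[
\sum_{j=1}^m q_j\,[r,x_j]=0,\qquad\text{where }
q_j:=\overline u\,\partial_j\overline a-\overline a\,\partial_j\overline u
\in K[x_1,\dots,x_m]\,.
\]
If $r\in\uu_{t+2D}$, then each $[r,x_j]$ lies in $\uu_D$, which is spanned by
elements of $\mathcal{B}$ different from $x_1,\dots,x_m$. So we may substitute
any $\lambda\in K^m$ for $(x_1,\dots,x_m)$ without changing the $[r,x_j]$. We
find that $\sum_jq_j(\lambda)x_j$ commutes with $\uu_{t+2D}$. By
Lemma~\ref{lem:centralizer} all $q_j(\lambda)$ vanish, and hence all $q_j$ are
zero.

Thus all partial derivatives of $\overline u/\overline a$ vanish, and
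$\overline u=\kappa\overline a$ for some $\kappa\in K^\times$. The element
$u-\kappa a$ satisfies the hypotheses made on $u$. If it were non-zero, its
leading term would be proportional to $\overline a$, although its degree is
smaller than that of $a$. So $u=\kappa a$.
\end{proof}

\begin{proposition}[ideals meet the contraction subalgebra]
\label{prop:intersection}
A non-zero ideal $I$ of $U_\chi$ has non-zero intersection with
$U_\chi(\uu)$. A non-zero $\g'$-stable prime ideal $P$ of $S_\chi$ has
non-zero intersection with $S_\chi(\uu)$.
\end{proposition}
\begin{proof}
Choose distinct $x_1,\dots,x_m\in\mathcal{B}$, with $m\geq1$, such that some
non-zero element of $I$ is a linear combination of monomials
$x^{\mathbf l}=x_1^{l_1}\cdots x_m^{l_m}$. Let $D$ bound the absolute values of
the $\eta$-values of the $x_j$. Order $\mathbb{N}^m$ first by
$|\mathbf l|=l_1+\dots+l_m$ and then lexicographically. For $t\geq D$ put
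\[
M(t,\mathbf k):=\sum_{\mathbf l\leq\mathbf k}U_\chi(\uu_t)\,x^{\mathbf l}\,.
\]
No $x_j$ lies in $\uu_t$, so the $x^{\mathbf l}$ are linearly independent over
$U_\chi(\uu_t)$ acting on the left. Let $\mathbf k$ be the least multi-index
such that $I\cap M(t,\mathbf k)\neq0$ for all $t\geq D$. It suffices to show
that $\mathbf k=0$.

If not, then $\mathbf k$ has a predecessor $\mathbf k'$, and there is
$t\geq D$ with $I\cap M(t,\mathbf k')=0$. Put $t':=t+|\mathbf k|D$. For
$s\geq0$, each $\ad x_j$ maps $U_\chi(\uu_{s+D})$ into $U_\chi(\uu_s)$. Moving
an element $b\in U_\chi(\uu_{t'})$ to the left past one factor at a time, we
obtain
\begin{equation}\label{eq:move}
x^{\mathbf l}b\in bx^{\mathbf l}+
\sum_{|\mathbf l'|<|\mathbf l|}U_\chi(\uu_t)\,x^{\mathbf l'}
\qquad\text{for all }\mathbf l\leq\mathbf k\,.
\end{equation}
Choose $0\neq u\in I\cap M(t',\mathbf k)$, and let $a\in U_\chi(\uu_{t'})$ be
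the coefficient of $x^{\mathbf k}$ in $u$. By the choice of $t$ we have
$a\neq0$. For $r\in U_\chi(\uu_{t'})$, apply \eqref{eq:move} with $b=ra$. It
shows that $aru$ and $ura$ are elements of $M(t,\mathbf k)$ in which
$x^{\mathbf k}$ has the same coefficient $ara$. So their difference lies in
$I\cap M(t,\mathbf k')=0$. Lemma~\ref{lem:proportional} gives $u\in Ka$. This
is impossible, because $u$ involves $x^{\mathbf k}$ and $\mathbf k\neq0$.

We turn to $P$. Choose $0\neq p\in P$ of least degree. Now let
$x_1,\dots,x_m\in\mathcal{B}$ be the variables occurring in $p$, and define
$D$ as before. Let $F$ be the field of fractions of $S_\chi/P$, and $L$ its
subfield generated over $K$ by the images of the $x_j$. The images
$p_j\in L$ of the derivatives $\partial_jp$ are non-zero by the choice of $p$.
So $x:=\sum_jx_j\otimes p_j$ is a non-central element of $\g\otimes L$. By
Lemma~\ref{lem:centralizer} over $L$, there are root vectors $r\in\g$ of
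arbitrarily large $\eta$-value with $[r,x]\neq0$. Choose $m+1$ of them,
$r_0,\dots,r_m$, whose $\eta$-values exceed $D$ and differ pairwise by more
than $2D$.

Let $E\subseteq\uu$ be the span of all the $[r_i,x_j]$. The elements $[r_i,x]$
of $E\otimes L$ involve disjoint sets of $\eta$-values, so they are linearly
independent over $L$. The natural $L$-linear map $E\otimes L\to F$ sends
$[r_i,x]$ to the image of $\{r_i,p\}$, which is zero. Hence the field
generated by $L$ and the image of $E$ has transcendence degree at most
$m+\dim E-(m+1)<\dim E$ over $K$. A basis of $E$ is therefore algebraically
dependent modulo $P$.
\end{proof}

The next two lemmas provide the second and the third step.

\begin{lemma}[producing a factor in the Cartan subalgebra]\label{lem:cartan}
Let $p\in S_\chi(\uu)$ be non-constant. There is a product $Y$ of root vectors
such that, for the adjoint action,
$Y.p\in S_\chi(\pp)\setminus S_\chi(\uu)$. The same holds with $U_\chi$ in
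place of $S_\chi$.
\end{lemma}
\begin{proof}
By symmetrization it suffices to treat $S_\chi$. Consider the differential
\[
d\colon S_\chi\longrightarrow(\g/\cc)\otimes S_\chi,\qquad
dq:=\sum_{x\in\mathcal{B}}x\otimes\frac{\partial q}{\partial x}\,.
\]
It is a derivation that commutes with the action of $\g$ on the generators of
$S_\chi$, so it is a homomorphism of $\g$-modules. Let $d_sq$ be the component
of $dq$ whose first tensor factor has $\eta$-value $s$. Then $q$ lies in
$S_\chi(\pp)$ if and only if $d_sq=0$ for all $s<0$, and in $S_\chi(\uu)$ if
and only if $d_sq=0$ for all $s\leq0$.

Let $t>0$ be the least number with $d_tp\neq0$. Write
$d_tp=\sum_iv_i\otimes q_i$ with non-zero $v_i\in\g^t$ and linearly
independent $q_i$. Apply Lemma~\ref{lem:descent} to $v_1$, and put
$Y:=y_m\cdots y_1$. Then $d(Y.p)=Y.dp$ is a sum of terms in which some of the
$y_j$ act on the first factor of some $d_sp$, with $s\geq t$, and the other
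$y_j$ act on the second factor. The $\eta$-values of the $y_j$ are negative
and add up to $-t$. So the first factor of such a term has $\eta$-value at
least $0$, with equality only if $s=t$ and all the $y_j$ act on it. Thus
$d_s(Y.p)=0$ for $s<0$, and
\[
d_0(Y.p)=\sum_i(Y.v_i)\otimes q_i\,.
\]
This sum is non-zero because $Y.v_1\notin\cc$.
\end{proof}

\begin{lemma}[lowering the degree]\label{lem:lower}
Let $u\in U_\chi(\pp)\setminus U_\chi(\uu)$. There are $k\geq1$ and a non-zero
$v\in U_\chi(\pp)$ such that $\deg v<\deg u$ and $[u,z_k]=z_kv$. The same
holds for $S_\chi$ and the Poisson bracket.
\end{lemma}
\begin{proof}
Write $u=\sum_jP_ja_j$, where the $a_j$ are distinct ordered monomials in
$\mathcal{B}\cap\uu$ and $0\neq P_j\in U_\chi(\h)$. Then
$\deg P_j+\deg a_j\leq\deg u$. We regard the $P_j$ as polynomial functions on
the affine space of those $\lambda\in\h^*$ that extend $\chi$. One of them,
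say $P_1$, is not constant.

By Lemma~\ref{lem:commute}, $z_k$ commutes with all the $a_j$ when $k$ is
large. As $hz_k=z_k(h-\beta_k(h))$ for $h\in\h$, we then have
\[
[u,z_k]=z_kv_k,\qquad
v_k:=\sum_j\bigl(P_j(\lambda-\beta_k)-P_j(\lambda)\bigr)a_j\,,
\]
and $v_k$ has smaller degree than $u$. For every $m$, the roots
$\beta_{mn+1},\dots,\beta_{mn+n}$ span $(\h/\cc)^*$. In characteristic zero, a
non-constant polynomial cannot be invariant under the translations by all
vectors of a spanning set. Applying this to $P_1$, we see that $v_k\neq0$ for
arbitrarily large $k$.

For $S_\chi$ the argument is the same, with the derivative of $P_j$ in the
direction $-\beta_k$ in place of the difference.
\end{proof}

\begin{proof}[Proof of assertions 1 and 2 of Theorem~\ref{thm:strong}]
Suppose that some non-zero ideal of $U_\chi$ does not contain $\g'$, and
enlarge it to an ideal $I$ that is maximal with this property. By
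Proposition~\ref{prop:intersection} we can choose a non-zero
$u\in I\cap U_\chi(\pp)$ of least degree. It is not a scalar, since $I$ is
proper. The adjoint action preserves $I$ and does not raise degrees, so by
Lemma~\ref{lem:cartan} we may assume that $u\notin U_\chi(\uu)$.
Lemma~\ref{lem:lower} yields a non-zero $v\in U_\chi(\pp)$ of smaller degree
with $z_kv\in I$. By Lemma~\ref{lem:cancel} we have $v\in I$, which
contradicts the choice of $u$.

For a non-zero $\g'$-stable prime ideal $P$ of $S_\chi$, the same three steps
yield $v\notin P$ with $z_kv\in P$. Hence $z_k\in P$. Since $z_k$ generates
$\g'$ as an ideal of $\g'$ by (K2), the ideal $P$ contains $\g'$.
\end{proof}

For the remaining assertions we let the central character vary. Write
$U:=U(\g)$, and let $J$ be the ideal of $U$ generated by $\g'$, or
equivalently by $e_1$. Thus $U/J=U(\g/\g')$. Note that $U$ is a free
$Z$-module.

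\begin{lemma}[ideals above a central prime]\label{lem:generic}
Let $\qq$ be a prime ideal of $Z$. Then $U/\qq U$ is a domain. If $I$ is an
ideal of $U$ that strictly contains $\qq U$, then $sJ\subseteq I$ for some
$s\in Z\setminus\qq$.
\end{lemma}
\begin{proof}
Let $L$ be the field of fractions of $Z/\qq$. The map $\cc\to L$ extends to an
$L$-linear form $\chi$ on $\cc\otimes L$, and $U\otimes_ZL$ is the algebra
$U_\chi$ attached to $\g\otimes L$. This algebra is a domain, because its
associated graded algebra is one. It contains $U/\qq U$, because $U$ is free
over $Z$. The $L$-span of $I/\qq U$ is a non-zero ideal in it, so it contains
$e_1$ by assertion~1 over $L$. Clearing denominators gives
$s\in Z\setminus\qq$ with $se_1\in I$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:strong}]
The ideals listed in assertion~3 are prime. Conversely, let $P$ be a prime
ideal of $U$. Then $\qq:=P\cap Z$ is prime. If $P\neq\qq U$, then
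Lemma~\ref{lem:generic} gives $(sU)J\subseteq P$ with $s\notin P$, and so
$J\subseteq P$.

Suppose that the chain condition fails. The ring $Z$ is Noetherian, so we can
choose an ideal $\qq$ of $Z$ that is maximal subject to $U/\qq U$ not being a
Noetherian $U$-bimodule. The $Z$-module $Z/\qq$ has a finite filtration with
quotients $Z/\qq_i$, where the $\qq_i\supseteq\qq$ are prime. Tensoring with
$U$, we see that some $U/\qq_iU$ is not Noetherian. So $\qq=\qq_i$ is prime.

Take an infinite strictly increasing chain of ideals containing $\qq U$. By
Lemma~\ref{lem:generic}, its second term contains $\qq U+sJ$ for some
$s\in Z\setminus\qq$. Multiplication by $s$ gives an exact sequence of
bimodules
\[
U/J\longrightarrow U/(\qq U+sJ)\longrightarrow U/(\qq+sZ)U\longrightarrow0\,.
\]
The first term is a polynomial ring in finitely many variables, and the third
is Noetherian by the choice of $\qq$. So the middle term is Noetherian, a
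contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\chi\neq0$, then the image of $\g'$ in $U_\chi$ contains $1$. So
assertions~1 and~2 and the chain condition are contained in
Theorem~\ref{thm:strong}.

Let $M$ be a simple module. Since $U(\g)$ has countable dimension over $\C$,
every endomorphism of $M$ is a scalar. Hence $\cc$ acts through some $\chi$.
If $\g'.M\neq0$, then $M$ is a faithful $U_\chi$-module by
Theorem~\ref{thm:strong}. Otherwise all of $\g$ acts by scalars, and $M$ is a
one-dimensional highest weight module. Finally, any $\chi$ extends to some
$\lambda\in\h^*$ with $\lambda(\alpha_1^\vee)\neq0$. The algebra $\g'$ acts
non-trivially on a simple module of highest weight $\lambda$, so the
annihilator of this module is the kernel of $U(\g)\to U_\chi$.
\end{proof}

We record the geometric meaning of the second assertion of
Theorem~\ref{thm:strong}. Let $G$ be the group generated by the automorphisms
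$\exp(t\ad e_i)$ and $\exp(t\ad f_i)$ with $t\in K$. It acts on the full dual
$\g^*$.

\begin{corollary}[density of coadjoint orbits]\label{cor:orbits}
Suppose that $\xi\in\g^*$ does not vanish on $\g'$, and put
$\chi:=\xi|_\cc$. Then no non-zero element of $S_\chi$ vanishes on $G.\xi$.
In other words, $G.\xi$ is Zariski dense among the linear forms extending
$\chi$.
\end{corollary}
\begin{proof}
Let $P$ be the largest $\g'$-stable ideal of $S_\chi$ inside the maximal ideal
of $\xi$. In characteristic zero, the largest ideal that is contained in a
prime ideal and is stable under a given set of derivations is prime
\cite[Lemma~3.3.2]{Dixmier}. As $P$ does not contain $\g'$, it is zero. The
ideal of $G.\xi$ is stable under $G$, hence under $\ad e_i$ and $\ad f_i$. So
it is contained in $P$.
\end{proof}

\section{The case of a decomposable Cartan matrix}\label{sec:decomposable}

If $A$ is decomposable, then $U(\g(A))$ is the tensor product of the
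enveloping algebras attached to the components of $A$. The following result
allows us to remove the indefinite components one at a time.

\begin{proposition}[prime ideals in tensor products]\label{prop:tensor}
Let $\g$ and $\chi$ be as in Theorem~\ref{thm:strong}, let $B$ be a unital
$K$-algebra, and let $P$ be a prime ideal of $U_\chi\otimes B$. Then
$P_0:=\{b\in B\colon 1\otimes b\in P\}$ is a prime ideal of $B$, and either
$P$ contains $\g'\otimes1$ or $P=U_\chi\otimes P_0$.
\end{proposition}
\begin{proof}
If $B_1,B_2$ are ideals of $B$ with $B_1B_2\subseteq P_0$, then
$(U_\chi\otimes B_1)(U_\chi\otimes B_2)\subseteq P$. So $P_0$ is prime.
Replacing $B$ by $B/P_0$, we may assume that $P_0=0$.

Suppose that $P\neq0$. Choose a non-zero $x=\sum_{j=1}^mu_j\otimes b_j$ in $P$
with $m$ least. Then the $u_j$ are linearly independent, and so are the $b_j$.
For $r\in U_\chi$, the element
\[
(u_1r\otimes1)\,x-x\,(ru_1\otimes1)=\sum_{j=2}^m(u_1ru_j-u_jru_1)\otimes b_j
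\]
of $P$ is shorter than $x$, so it is zero. By Lemma~\ref{lem:proportional}
each $u_j$ is a multiple of $u_1$, and hence $m=1$. Thus $P$ contains the
product of the ideals $U_\chi u_1U_\chi\otimes B$ and $U_\chi\otimes Bb_1B$.
It does not contain the second, so it contains the first. By
Theorem~\ref{thm:strong} it contains $\g'\otimes1$.
\end{proof}

\begin{corollary}[Duflo's theorem in the absence of affine components]
Let $A$ be a generalized Cartan matrix with no component of affine type. Over
$\C$, every primitive ideal of $U(\g(A))$ is the annihilator of a simple
highest weight module.
\end{corollary}
\begin{proof}
We prove this for all prime ideals $P$ such that $U(\g(A))/P$ has center
$\C$. Primitive ideals are of this kind, because simple modules have only
scalar endomorphisms. We use induction on the number of indefinite components.
If there are none, then $\g(A)$ is semisimple. A prime ideal with a central
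character is then primitive \cite[Section~8.5]{Dixmier}, and Duflo's theorem
applies.

Otherwise write $\g(A)=\g_1\oplus\g_2$, where $\g_1$ belongs to an indefinite
component, and put $B:=U(\g_2)$. Modulo $P$, the center of $\g_1$ acts through
some $\chi$. If $P$ contains $\g_1'$, then all of $\g_1$ is central modulo $P$
and so acts by scalars. In both cases of Proposition~\ref{prop:tensor} we
therefore have
\[
P=P_1\otimes B+U(\g_1)\otimes P_0\,,
\]
where $P_1$ is one of the ideals in assertion~3 of Theorem~\ref{thm:main}. So
$P_1=\Ann(M_1)$ for a simple highest weight module $M_1$. The prime ring
$B/P_0$ has center $\C$, so by induction $P_0=\Ann(M_2)$ for a simple highest
weight module $M_2$. Then $M_1\otimes M_2$ is a simple highest weight module
with annihilator $P$.
\end{proof}

Our method does not reach the affine components. There the imaginary root
spaces are contracted in neither direction, and
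Proposition~\ref{prop:neutral} fails. At non-zero level the ideals are
described in \cite{BiswalSierra}. Among indecomposable matrices, the case
covered neither by \cite{Duflo}, nor by that description, nor by
Theorem~\ref{thm:main} is thus that of affine type at level zero.

\end{document}
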